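\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\pr}{\mathsf{p}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title[A sharp form of the Berry-Tabor conjecture for boxes]{Values of diagonal quadratic forms at integers and a sharp form of the Berry-Tabor conjecture for boxes}
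\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
According to Berry and Tabor, the energy levels of a typical integrable quantum system are locally distributed like a Poisson process. We determine exactly which rectangular boxes of dimension $d\geq3$ obey this prediction at the level of pair correlation. In dimension three the criterion consists of two explicit Diophantine conditions. Kim, Marklof and Welsh obtained Poisson pair correlation in that dimension when the squared ratios of the sides are $\kappa$-Diophantine with $\kappa$ close to $1$. We find that every $\kappa<2$ is admissible, that $\kappa=2$ is not, and that Liouville ratios can occur. The main step is to determine, up to a constant factor, the number of pairs of integer vectors whose coordinatewise product lies in an arbitrary symmetric convex body. This uses the geometry of numbers, a sieve and the four functions theorem.
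\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Berry-Tabor conjecture}

Berry and Tabor \cite{BT} predicted that the energy levels of a typical quantum system with integrable classical limit look, on the scale of their mean spacing, like the points of a Poisson process. The purpose of this paper is to say exactly what ``typical'' means for the pair correlation of a particle in a box.

Let $d\geq3$. The Dirichlet eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$ of a box with sides $\ell_1,\dots,\ell_d$ are the values of
\[
Q_0(m)=\sum_{j=1}^dx_jm_j^2,\qquad x_j=\pi^2/\ell_j^2,
\]
at $m\in\N^d$, where $\N=\{1,2,\dots\}$. If $c_d$ is the volume of $\{u\in\R_{>0}^d:Q_0(u)<1\}$, the numbers $\xi_i=c_d\lambda_i^{d/2}$ have mean spacing one. We call the box \emph{Poissonian} if
\[
\lim_{T\to\infty}\frac1T\#\{(i,j):i\neq j,\ \xi_i<T,\ \xi_j-\xi_i\in A\}=\vol(A)
\]
for every bounded Borel set $A\subset\R$ whose boundary is a null set.

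A number $y$ is $\kappa$-Diophantine if $|y-r/q|\gg q^{-1-\kappa}$ for all fractions $r/q$. Kim, Marklof and Welsh \cite[Theorem 1.1]{KMW} proved that a three-dimensional box is Poissonian if all ratios $x_i/x_j$, $i\neq j$, are $\kappa$-Diophantine with $\kappa$ sufficiently close to $1$. We replace this hypothesis by a necessary and sufficient one. For $n\in\N$ and primitive $w\in\N^3$ put
\[
\tau^*(n)=\prod_{p^e\|n}\Big(1+e\,\frac{p-1}{p+1}\Big),\qquad
\fS(w)=\sum_{c=1}^\infty\frac{\varphi(c)}{c^3}(c,w_1)(c,w_2)(c,w_3),
\]
where $\varphi$ is Euler's function. Then $1\leq\tau^*(n)\ll n^\eps$ and $1\leq\fS(w)\ll|w|^\eps$.

\begin{thm}\label{thm:three}
A box in $\R^3$ is Poissonian if and only if both of the following hold.
\begin{enumerate}
\item[(i)] For all $i\neq j$ the ratio $x_i/x_j$ is irrational, and its continued fraction convergents $r_n/q_n$ satisfy $\tau^*(r_nq_n)\log q_{n+1}=o(q_n)$.
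\item[(ii)] We have $|w|^2\,|w\times x|/\fS(w)^3\to\infty$ as $|w|\to\infty$ with $w\in\N^3$ primitive.
\end{enumerate}
\end{thm}

In particular, it is enough that one ratio be $\kappa$-Diophantine with $\kappa<2$ and that the others be irrational with $\log q_{n+1}\ll q_n^{1-\eps}$. The last condition allows Liouville numbers. The range $\kappa<2$ is optimal. Indeed, let $y>0$ have partial quotients $a_{n+1}=q_n$ and take $x=(1,y,1+y)$. All ratios are $2$-Diophantine, but (ii) fails along $w=(q_n,r_n,q_n+r_n)$.

The parameters $(x_2/x_1,x_3/x_1)$ of the non-Poissonian boxes form a set of Hausdorff dimension exactly one. This is because (i) fails on a nonempty family of lines indexed by rational or Liouville numbers, while (ii) fails on a set of dimension at most one by Jarn\'\i k's theorem.

For flat two-dimensional tori, Poisson pair correlation was proved under a Diophantine condition by Eskin, Margulis and Mozes \cite{EMM05}, and with a rate by Lindenstrauss, Mohammadi and Wang \cite{LMW}. Results for random tori are due to Sarnak \cite{Sa97}, VanderKam \cite{VK} and, in the rectangular case, Blomer and Li \cite{BL}. For inhomogeneous forms, Marklof \cite{Ma02} found the critical Diophantine exponent in each dimension.

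\subsection{The criterion in every dimension}

By a \emph{body} we mean a compact convex set with nonempty interior which is symmetric about the origin. Let $M$ be large and put $L=M^{d-2}$. Two eigenvalues $Q_0(m),Q_0(n)$ of size $M^2$ are about a mean spacing apart when $k=(m_j^2-n_j^2)_j$ lies in a bounded dilate of the body
\[
B_M=\{k\in\R^d:|k_j|\leq M^2\text{ for all }j,\ |x\cdot k|\leq1/L\}.
\]

Let $V\subset\R^d$ be a rational subspace and $V_\Z=V\cap\Z^d$. Let $\vol_V$ be the Lebesgue measure on $V$ for which $V_\Z$ has covolume one, and let $J=J(V)$ be the set of $j$ such that $k_j$ does not vanish identically on $V$. Define
\[
\sigma_p(V)=\int_{V_\Z\otimes\Z_p}\prod_{j\in J}\Big(1-\frac1p\Big)\big(1+v_p(k_j)\big)\dd k,\qquad
\fS_M(V)=\prod_{p\leq M}\sigma_p(V),
\]
where $v_p$ is the $p$-adic valuation and $\mathrm{d}k$ is the Haar probability measure. For a body $B\subset[-M^2,M^2]^d$ set
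\begin{equation}\label{eq:Phi}
\Phi_M(V,B)=M^{d-|J|}\,\fS_M(V)\int_{V\cap B}\prod_{j\in J}\log\frac{4M^2}{1+|k_j|}\dd\vol_V(k),
\end{equation}
with $\Phi_M(0,B)=M^d$. Up to constants, this is the Hardy-Littlewood prediction for the number of pairs $m,n$ with $k\in V\cap B$. For $B=B_M$, the subspace $V=0$ gives the diagonal pairs and $V=\R^d$ gives the Poisson term. Both are of order $M^d$.

\begin{thm}\label{thm:main}
A box in $\R^d$, $d\geq3$, is Poissonian if and only if
\begin{equation}\label{eq:crit}
\lim_{M\to\infty}\ M^{-d}\sup_{V\neq0,\,\R^d}\Phi_M(V,B_M)=0,
\end{equation}
the supremum being over rational subspaces.
\end{thm}

Theorem \ref{thm:three} follows by evaluating \eqref{eq:crit}, which we do in Section \ref{sec:dioph}. There we also deduce the following.

\begin{cor}\label{cor:alg}
Suppose that all ratios $x_i/x_j$ are algebraic. Then the box is Poissonian if and only if $\dim_\Q\sum_{j\in J}\Q x_j>|J|/2$ for every nonempty $J\subset\{1,\dots,d\}$.
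\end{cor}

For example, the box with $x=(1,\sqrt2,1+\sqrt2,2+\sqrt2)$ is not Poissonian, although all its ratios are $1$-Diophantine. We make no claim about rates of convergence, higher correlations or non-rectangular tori.

\subsection{Escape of mass and a counting theorem}

Following \cite{Ma02,Ma03,KMW}, we express the pair correlation as an average of a theta function along a unipotent orbit in a product of $d$ quotients of $\SL(2,\R)$. In Section \ref{sec:asymp} we show that the box is Poissonian exactly when this average has no escape of mass outside one short arc. To decide when that happens we need a count which loses no unbounded factor, not even a logarithm.

For $1\leq Y\leq M^{1/10}$ put $A_1=M/Y$ and $A_2=\dots=A_d=M$, and let
\[
N_{M,Y}(B)=\#\{(a,b)\in\N^d\times\Z^d:a_j\leq A_j,\ |b_j|\leq M^2/A_j,\ (a_jb_j)_j\in B\}.
\]
Write $\Psi_M(B)=\sup_V\Phi_M(V,B)$, where $V$ runs over all rational subspaces.

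\begin{thm}\label{thm:count}
There is $\delta=\delta(d)>0$ such that, for $M\geq M_0(d)$ and every body $B\subset[-M^2,M^2]^d$,
\begin{equation}\label{eq:upper}
N_{M,Y}(B)\ll_d\sup_{V\neq0}\Phi_M(V,B)+Y^{-\delta}M^d.
\end{equation}
If $1\in J(V)$ or $Y=1$, then also
\begin{equation}\label{eq:lower}
\Phi_M(V,B)\ll_dN_{M,Y}(B)+M^{-1/3}\Psi_M(B).
\end{equation}
In particular $N_{M,1}(B)\asymp_d\Psi_M(B)$.
\end{thm}

Section \ref{sec:escape} derives Theorem \ref{thm:main} from this result, which is proved in Sections \ref{sec:count} and \ref{sec:divisor}. The upper bound has two steps. First we lower the range of $a_j$ from $M$ to $M^{1-\eta}$, one coordinate at a time, by moving small primes between $a_j$ and $b_j$. This step is modelled on Heath-Brown's treatment of $\alpha n^2$ modulo one \cite[Theorem 2]{HB}. It leaves a sum over $a$ of a maximum over subspaces. Second, we interchange the sum and the maximum. For this we combine the sum-intersection inequality and the convex weights of Eskin, Margulis and Mozes \cite[Section 5]{EMM98} with the four functions theorem \cite{AD}. Unlike \cite{KMW}, we need no effective equidistribution theorem.

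\section{Preliminaries}

We write $\e(t)=\exp(2\pi it)$, $\tau$ for the divisor function, $a\sim A$ for $A/2<a\leq A$, and $\langle S\rangle$ for the real span of $S$. The parameter $M$ is always large. Implied constants may depend on $d$ and $\eps$, and on $x$ and test functions where these occur.

\subsection{Theta functions}

Let $G=\SL(2,\R)$, let $\Gamma$ be the principal congruence subgroup of level $2$, and let $\mu$ be the Haar probability measure on $X=\Gamma\backslash G$ or on $X^d$. The function
\[
\alpha(g)=\max_{0\neq w\in\Z^2}|wg|_\infty^{-1}\geq1
\]
is proper on $X$. Since $\mu\{\alpha>Y\}\asymp Y^{-2}$, it is integrable but not square integrable. On $X^d$ put $\alpha_d(g)=\prod_j\alpha(g_j)$. Let
\[
n(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad g_M(t)=n(t)\begin{pmatrix}M^{-1}&0\\0&M\end{pmatrix},\qquad\bg_M(\xi)=\big(g_M(x_j\xi)\big)_{j\leq d},
\]
so that $(c,l)g_M(t)=(c/M,M(ct+l))$. For a Schwartz function $f$ on $\R^2$ define
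\[
W_f(u,y)=\int f(s+\tfrac u2,s-\tfrac u2)\e(sy)\dd s,\qquad
\Theta_f(g)=\sum_{c,l\in\Z}(-1)^{cl}W_f((c,l)g).
\]
Then $\Theta_f$ is a continuous function on $X$, and $\Theta_f\ll\alpha$.

\begin{lem}\label{lem:theta}
We have
\[
\Theta_f(g_M(t))=\frac1M\sum_{m,n\in\Z}f\Big(\frac mM,\frac nM\Big)\e\big(\tfrac12t(m^2-n^2)\big),\qquad
\int\Theta_f\dd\mu=\sum_\pm\int f(s,\pm s)\dd s.
\]
\end{lem}

\begin{proof}
For the first formula put $m=n+c$ and apply Poisson summation in $n$. By Siegel's mean value formula, the sum of $W_f(wg)$ over the nonzero $w$ in any one class modulo $2$ has mean $\frac14\int W_f$. So $\Theta_f$ has mean $W_f(0)+\frac12\int W_f$, which is the second formula.
\end{proof}

For a product $F(u,u')=\prod_jf_j(u_j,u_j')$ we put $\Theta_F(g)=\prod_j\Theta_{f_j}(g_j)$.

\begin{lem}\label{lem:gauss}
Let $F(u,u')=\exp(-Q_0(u)-Q_0(u'))$. Then $\Theta_F(\bg_M(\xi))\geq0$ and
\[
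\alpha_d(\bg_M(\xi))\ll\sum_{r=0}^d\Theta_F\big(\bg_{2^{-r/2}M}(2^r\xi)\big).
\]
Moreover $\alpha(g_{2^{-r/2}M}(2^rt))\asymp\alpha(g_M(t))$ for $0\leq r\leq d$.
\end{lem}

\begin{proof}
The last claim holds because the two lattices, after a bounded rescaling, are commensurable with bounded index. Let $\vartheta(z)=(\operatorname{Im}z)^{1/2}|\sum_m\e(m^2z/2)|^2$. By Lemma \ref{lem:theta}, the $r$th summand is a positive constant times $\prod_j\vartheta(2^rz_j)$, where $z_j=x_j(\xi+i/\pi M^2)$. The function $\vartheta$ is invariant under the theta group and has no zeros. It grows like the square root of the height at every cusp other than the fractions with odd numerator and odd denominator.

If $\alpha(g_M(x_j\xi))$ is bounded, then $\vartheta(2^rz_j)\gg1$ for all $r\leq d$. Otherwise $z_j$ lies deep in a horoball at some rational $q$, and $2^rz_j$ lies deep in a horoball at $2^rq$. So $\vartheta(2^rz_j)\gg\alpha(g_M(x_j\xi))$ for all but at most one $r$. One of the $d+1$ values of $r$ therefore works for every $j$.
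\end{proof}

\subsection{Lattice points}

\begin{lem}\label{lem:geom}
Let $\Lambda\subset\Z^d$ be a subgroup and $B$ a body.
\begin{enumerate}
\item[(i)] For $0<t\leq1$,
\[
\log\frac{|\Lambda\cap B|}{|\Lambda\cap tB|}=\int_t^1\dim\langle\Lambda\cap uB\rangle\,\frac{\mathrm{d}u}u+O(1).
\]
In particular $|\Lambda\cap B|\ll t^{-d}|\Lambda\cap tB|$.
\item[(ii)] If $V=\langle V\cap\Lambda\rangle$, then $|\Lambda\cap B|\gg\vol_V(V\cap B)/[V_\Z:V\cap\Lambda]$. For $V=\langle\Lambda\cap B\rangle$ the two sides are comparable.
\item[(iii)] If $B^\circ$ is the polar body, then $|\Z^d\cap B|\asymp\vol(B)\,|\Z^d\cap B^\circ|$.
\end{enumerate}
\end{lem}

\begin{proof}
If $s_i$ are the successive minima of $B$ with respect to $\Lambda$, then $|\Lambda\cap tB|\asymp\prod_i\max(1,t/s_i)$. This gives (i). Together with Minkowski's second theorem in $V$ it gives (ii), and with Mahler's relation $s_is^\circ_{d+1-i}\asymp1$ it gives (iii). See \cite[Chapter VIII]{Ca} and \cite[Chapter 3]{TV}.
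\end{proof}

\subsection{Local densities}

Let $V\neq0$ and $J=J(V)$. For $a\in\N^J$, let $\pr_V(a)$ be the reciprocal of the index in $V_\Z$ of $\{k:a_j\mid k_j\text{ for }j\in J\}$. This is the probability of these divisibilities for a Haar random $k\in V_\Z\otimes\widehat\Z$. Hence
\begin{equation}\label{eq:smooth}
\fS_y(V)=\prod_{p\leq y}\Big(1-\frac1p\Big)^{|J|}\sum_a\pr_V(a),
\end{equation}
summed over those $a$ whose coordinates have no prime factor above $y$. Let $D_j>0$ generate the image of $V_\Z$ under $k\mapsto k_j$, and put $D(V)=\max_{j\in J}D_j$.

\begin{lem}\label{lem:local}
Let $B\subset[-M^2,M^2]^d$ be a body.
\begin{enumerate}
\item[(i)] We have $1\leq\fS_M(V)\ll(MD(V))^\eps$.
\item[(ii)] With $X_j=\max_{V\cap B}|k_j|$, the integral in \eqref{eq:Phi} is comparable to $\vol_V(V\cap B)\prod_{j\in J}\log\frac{4M^2}{1+X_j}$.
\item[(iii)] $\Psi_M(B)$ is finite, and $\Phi_M(V,B)\ll M^{-1/3}\Psi_M(B)$ if $D(V)>M^{3/2}$.
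\item[(iv)] If $D(V)\leq M^{3/2}$, then $\fS_M(V)\ll\fS_{M^\eps}(V)$, and $\sum_{a_j\sim C_j}\pr_V(a)\gg\fS_M(V)$ whenever all $C_j\geq M^{4/5}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The lower bound follows from \eqref{eq:smooth} and $\pr_V(a)\geq\prod a_j^{-1}$. Write $v_p(k_j)=v_p(D_j)+n_{j,p}$. The event $n_{j,p}\geq n$ has probability $p^{-n}$, and
\begin{equation}\label{eq:tilt}
1\leq\frac{1+v_p(k_j)}{1+v_p(D_j)}\leq1+n_{j,p}.
\end{equation}
Thus $\sigma_p(V)\leq(1+O(1/p))\prod_j(1+v_p(D_j))$. This proves the upper bound, and also the first claim of (iv).

(ii) Among the sections of $V\cap B$ on which $k_j$ is constant, the central one is largest, and $V\cap B$ contains a double cone over it. So $k_j$ has density $O(1/X_j)$ under the uniform measure on $V\cap B$, and $\log(X_j/|k_j|)$ has bounded moments. Now apply H\"older's inequality.

(iii) Let $D_j=D(V)>M^{3/2}$ and $V'=V\cap\{k_j=0\}$. Then $\vol_V(V\cap B)\leq2M^2D_j^{-1}\vol_{V'}(V'\cap B)$ and $|J(V')|<|J|$. By (i),
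\[
\Phi_M(V,B)\ll MD_j^{\eps-1}\Phi_M(V',B)\ll M^{-1/3}\Phi_M(V',B).
\]
On the other subspaces $\Phi_M(\cdot,B)$ is bounded, by (i) and Lemma \ref{lem:geom}(ii). Finiteness follows by induction on the dimension.

(iv) Let $y=M^{\eps_0}$ and $k_j^*=\prod_{p\leq y}p^{v_p(k_j)}$. Weight the Haar measure by $\prod_j\tau(k_j^*)$ and normalise. The primes remain independent, and by \eqref{eq:tilt} the mean of $n_{j,p}$ is still $O(1/p)$. So $\sum_j\sum_{p\leq y}n_{j,p}\log p$ has mean $O(\eps_0\log M)$. If $\eps_0=\eps_0(d)$ is small, then with probability at least $\frac12$ all $k_j^*$ are at most $M^{8/5}$. In that event at least half the divisors of each $k_j^*$ are at most $M^{4/5}$. By \eqref{eq:smooth} and Mertens' theorem,
\[
\sum_{a_j\leq M^{4/5}}\pr_V(a)\gg(\log M)^{|J|}\fS_M(V).
\]
By orthogonality, $\pr_V(a)=\prod a_j^{-1}\sum_{e_j\mid a_j}\beta(e)$. Here $\beta(e)\geq0$ counts the points of $(\Q/\Z)^J$ with exact denominators $e_j$ which annihilate $V_\Z$. Put $T=\sum_{e_j\leq M^{4/5}}\beta(e)/\prod e_j$. The displayed sum is $\ll(\log M)^{|J|}T$, while $\sum_{a_j\sim C_j}\pr_V(a)\gg T$.
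\end{proof}

\subsection{Sieve estimates}

We use three standard bounds.
\begin{enumerate}
\item[(S1)] For $2\leq P_0\leq P$ and $T\geq1$, the number of $n\leq T$ without prime factors in $(P_0,P]$ is $\ll T\log P_0/\log(2\min(P,T))$. This is Brun's sieve \cite[Chapter I.4]{Te}.
\item[(S2)] For $2\leq y\leq T$, the number of $n\leq T$ without prime factors above $y$ is $\ll T\exp(-\log T/(2\log y))$ \cite[Chapter III.5]{Te}.
\item[(S3)] If $(u,q)=1$, $I\geq M^\eps$ and $|u|+Iq\ll M^2$, then $\sum_{1\leq i\leq I}\tau(|u+iq|)\ll I\log M$, where a term with $u+iq=0$ is omitted. This is a case of Shiu's theorem \cite{Sh}.
\end{enumerate}

\section{Asymptotics of the pair correlation}\label{sec:asymp}

Let $Q(u,u')=Q_0(u)-Q_0(u')$. Define measures on $\R^{2d}\times\R$ by
\begin{align*}
\cN_M(F,\psi)&=M^{-d}\sum_{m\in\Z^{2d}}F(m/M)\psi(LQ(m)),\\
\cN_\infty(F,\psi)&=\int\psi\cdot\int F\,\delta(Q)+\psi(0)\sum_{\sigma\in\{\pm1\}^d}\int F(u,\sigma u)\dd u.
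\end{align*}
Here $\int F\,\delta(Q)=\int_\R(\int F\,\e(\xi Q))\dd\xi$ is the integral against the Leray measure on $\{Q=0\}$. If $F$ is a product and $\psi(s)=\int h(u)\e(us/2)\dd u$, then Lemma \ref{lem:theta} gives
\begin{equation}\label{eq:fourier}
\cN_M(F,\psi)=\frac1L\int h(\xi/L)\Theta_F(\bg_M(\xi))\dd\xi.
\end{equation}
The same lemma shows that the second term of $\cN_\infty(F,\psi)$ equals $\int h\cdot\int\Theta_F\dd\mu$.

For $K\geq1$ let $I_M(K,Y)$ be the integral of $L^{-1}\alpha_d(\bg_M(\xi))$ over the set of $\xi$ with
\[
M^{-3/2}\leq|\xi|\leq KL,\qquad\max_j\alpha(g_M(x_j\xi))\geq Y.
\]
We say that there is \emph{no escape of mass} if
\begin{equation}\label{eq:U}
\lim_{Y\to\infty}\limsup_{M\to\infty}I_M(K,Y)=0\qquad\text{for every }K.
\end{equation}
This implies the weaker property
\begin{equation}\label{eq:U0}
\limsup_{M\to\infty}I_M(K,1)<\infty\qquad\text{for every }K.
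\end{equation}

\begin{prop}\label{prop:equiv}
The following are equivalent: {\rm(a)} there is no escape of mass; {\rm(b)} $\cN_M\to\cN_\infty$ vaguely; {\rm(c)} the box is Poissonian.
\end{prop}

\subsection{Small $\xi$}

For $|\xi|\leq M^{-3/2}$, the shortest vector of $\Z^2g_M(x_j\xi)$ is $(1/M,Mx_j\xi)$. Hence $\alpha_d(\bg_M(\xi))\ll M^d(1+M^2|\xi|)^{-d}$, and
\begin{equation}\label{eq:small0}
\frac1L\int_{|\xi|\leq M^{-3/2}}\alpha_d(\bg_M(\xi))\dd\xi\ll1.
\end{equation}
For fixed $\zeta$, the Riemann sum $M^{-d}\Theta_F(\bg_M(\zeta/M^2))$ tends to $\int F\,\e(\zeta Q/2)$. Suppose that $h$ and $\psi$ are continuous and integrable. Then $\int\psi=2h(0)$, and dominated convergence gives
\begin{equation}\label{eq:small}
\frac1L\int_{|\xi|\leq M^{-3/2}}h(\xi/L)\Theta_F(\bg_M(\xi))\dd\xi\to\int\psi\cdot\int F\,\delta(Q).
\end{equation}

\subsection{Remaining $\xi$}

\begin{lem}\label{lem:equi}
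Assume \eqref{eq:U0}. For $h\in C_c(\R)$ and $\phi\in C_c(X^d)$,
\[
\frac1L\int h(\xi/L)\phi(\bg_M(\xi))\dd\xi\to\int h\cdot\int\phi\dd\mu.
\]
\end{lem}

\begin{proof}
We may take $h\geq0$ with $\int h=1$, so that the left side defines a probability measure. Since $L\to\infty$ and long closed horocycles equidistribute \cite{Sa81}, each marginal tends to $\mu$. Any limit $\nu$ is therefore a probability measure with Haar marginals. It is invariant under the unipotent flow $(n(x_js))_j$, because $g_M(t)n(s)=g_M(t+s/M^2)$. By \eqref{eq:U0}, $\int\alpha_d\dd\nu<\infty$. The horocycle flow is ergodic, so almost every ergodic component $\nu'$ of $\nu$ also has Haar marginals and satisfies $\int\alpha_d\dd\nu'<\infty$.

By Ratner's theorem \cite{Ra}, $\nu'$ is the invariant measure on a closed orbit of a connected subgroup of $G^d$. This subgroup projects onto each factor. Suppose it is proper. By Goursat's lemma, its projection to some pair of factors $i\neq j$ is $\{(g,bgb^{-1}):g\in G\}$ with $b\in\operatorname{GL}(2,\R)$. The projected orbit $\{(\Gamma g_ig,\Gamma g_jbgb^{-1})\}$ has finite invariant measure. Hence $g_jbg_i^{-1}$ commensurates $\Gamma$, and so is a multiple of a rational matrix. The values of $\alpha$ in the two factors are then comparable along the orbit. This gives $\int\alpha_d\dd\nu'\gg_{\nu'}\int\alpha^2\dd\mu=\infty$, a contradiction. So $\nu'=\mu$.
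\end{proof}

\subsection{Proof of Proposition \ref{prop:equiv}}

We first unfold, as in \cite[Section 2]{Ma02}. Restrict $\cN_M$ to $u,u'\in\R_{>0}^d$, and let $\nu_M$ be the image under $(u,u',s)\mapsto(Q_0(u'),s)$. It has mass $M^{-d}$ at each point $(\lambda,s)=(\lambda_i/M^2,L(\lambda_j-\lambda_i))$. The corresponding image of $\cN_\infty$ is
\[
\nu_\infty=\varrho(\lambda)^2\dd\lambda\dd s+\varrho(\lambda)\dd\lambda\,\delta_0(\mathrm{d}s),\qquad\varrho(\lambda)=\tfrac d2c_d\lambda^{d/2-1}.
\]
Locally uniformly we have $(\xi_i/M^d,\xi_j-\xi_i)=(c_d\lambda^{d/2},\varrho(\lambda)s+o(1))$. The limiting map takes $\nu_\infty$ to $\vol\otimes(\vol+\delta_0)$, where the atom accounts for the pairs $i=j$. Summing over dyadic ranges of $\xi_i$, we see that (c) holds if and only if $\nu_M\to\nu_\infty$ vaguely on $(0,\infty)\times\R$. The boundary of the orthant is $\cN_\infty$-null, so (b) implies (c).

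Assume (a), and let $h\in C_c^\infty(\R)$. Split $\Theta_F$ by a cutoff in $C_c(X^d)$ which equals $1$ where all $\alpha(g_j)\leq Y$. Then \eqref{eq:fourier}, \eqref{eq:U}, \eqref{eq:small} and Lemma \ref{lem:equi} give $\cN_M(F,\psi)\to\cN_\infty(F,\psi)$ for products $F$. For $F,\psi\geq0$, apply this to $\psi(s)\e(ts)$ for all real $t$. By L\'evy's continuity theorem the convergence extends to all $\psi\in C_c(\R)$. Linear combinations of such products are dense, so (b) follows.

Assume (c). Let $F$ be the Gaussian of Lemma \ref{lem:gauss} and $\psi(s)=\max(0,1-K|s|)$. The associated $h$ is a Fej\'er kernel, nonnegative everywhere and positive on $[-K,K]$. We claim that
\begin{equation}\label{eq:gaussconv}
\cN_M(F,\psi)\to\cN_\infty(F,\psi).
\end{equation}
For $I\subset\{1,\dots,d\}$, let $n_I$ be the part of $\cN_M(F,\psi)$ in which both halves of $m$ lie in $\N^I\times\{0\}$, and write $n_*$ for $n_{\{1,\dots,d\}}$. By (c) and the Cauchy-Schwarz inequality on unit intervals, there are $O(C(T+C))$ pairs with $\xi_i\leq T$ and $|\xi_i-\xi_j|\leq C$, for any $C\geq1$. So $\nu_M((0,R]\times[-1,1])\ll(1+R)^d(R^{d/2}+M^{-d})$. The Gaussian tails are therefore uniformly small, and $4^dn_*\to\cN_\infty(F,\psi)$.

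Keeping only the terms of $n_*$ that are diagonal outside $I$, we find $n_I\ll M^{|I|-d}n_*$. Now $n_I^{1/2}$ is the norm of an exponential sum over $\N^I\times\{0\}$ in $L^2(L^{-1}h(\xi/L)\,\mathrm{d}\xi)$. The exponential sum over $\Z^d$ is the combination of these with coefficients $2^{|I|}$. The triangle inequality gives \eqref{eq:gaussconv}.

Subtracting \eqref{eq:small}, we obtain
\begin{equation}\label{eq:minor}
\frac1L\int_{|\xi|\geq M^{-3/2}}h(\xi/L)\Theta_F(\bg_M(\xi))\dd\xi\to\int h\cdot\int\Theta_F\dd\mu.
\end{equation}
The integrand is nonnegative and $K$ is arbitrary, so Lemma \ref{lem:gauss} gives \eqref{eq:U0}. Hence Lemma \ref{lem:equi} applies. It shows that compactly supported truncations of $h$ and $\Theta_F$ already account for all but an arbitrarily small part of the limit in \eqref{eq:minor}. So \eqref{eq:U} holds with $\Theta_F$ as the integrand in place of $\alpha_d$. A second use of Lemma \ref{lem:gauss} gives (a). \qed

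\section{Escape of mass}\label{sec:escape}

Assuming Theorem \ref{thm:count}, we show that \eqref{eq:crit} is equivalent to \eqref{eq:U}. By Proposition \ref{prop:equiv} this proves Theorem \ref{thm:main}. In this section implied constants do not depend on the parameters $H,K,Y\geq1$, which are fixed while $M\to\infty$. By symmetry it suffices to single out the first coordinate.

\subsection{Duality}

Put $\eps_j=A_j/M^2$. The lattice $\Z^2g$ has $\asymp\alpha(g)/Y$ nonzero vectors of norm at most $1/Y$ if $\alpha(g)\geq Y$, and none otherwise. Hence
\begin{multline}\label{eq:point}
\alpha_d(\bg_M(\xi))\,\mathbf 1\{\alpha(g_M(x_1\xi))\geq Y\}\\
\asymp Y\,\#\{(a,w)\in\N^d\times\Z^d:a_j\leq A_j,\ |a_jx_j\xi-w_j|\leq\eps_j\}.
\end{multline}
Let $\cT_a$ be the Minkowski sum of the box $\prod_j[-\eps_j,\eps_j]$ and the segment $\{(a_jx_j\xi)_j:|\xi|\leq KL\}$, and let $l_a=\min_j\eps_j/(a_jx_j)$. The $\xi\in[-KL,KL]$ for which $(a,w)$ is counted form an interval of length at most $2l_a$. This interval is empty unless $w\in\cT_a$, and it has length at least $l_a$ if $w\in\frac12\cT_a$.

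We have $\vol(\cT_a)\asymp KL/(l_aYM^d)$. The polar body of $\cT_a$ is given by $\sum\eps_j|b_j|+KL|\sum x_ja_jb_j|\leq1$. So Lemma \ref{lem:geom} gives
\begin{multline}\label{eq:dual}
\frac YL\sum_al_a|\Z^d\cap H\cT_a|\\
\asymp\frac{KH^d}{M^d}\,\#\Big\{(a,b):a_j\leq A_j,\ |b_j|\leq\frac{M^2}{HA_j},\ \Big|\sum_jx_ja_jb_j\Big|\leq\frac1{HKL}\Big\}.
\end{multline}

\subsection{Sufficiency}

Assume \eqref{eq:crit}. Integrate \eqref{eq:point} over $M^{-3/2}\leq|\xi|\leq KL$ and divide by $L$. The terms with $w=0$ contribute
\[
\ll\frac YL\int_{M^{-3/2}}^\infty\prod_j\frac{\eps_j}{\xi}\dd\xi\ll M^{-(d-1)/2}.
\]
If $\cT_a$ contains a nonzero integer point, then $|\Z^d\cap\cT_a|\ll H^{-1}|\Z^d\cap H\cT_a|$ by Lemma \ref{lem:geom}(i). By \eqref{eq:dual}, the terms with $w\neq0$ contribute $\ll KH^{d-1}M^{-d}N_{M,Y}(H^{-1}B_M)$.

We estimate this by \eqref{eq:upper}. The proper nonzero subspaces give $o(M^d)$. Since $\fS_M(\R^d)=1$, Lemma \ref{lem:local}(ii) gives $\Phi_M(\R^d,H^{-1}B_M)\ll M^dH^{-d}(\log2H)^d$. Therefore
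\[
\limsup_{M\to\infty}I_M(K,Y)\ll KH^{-1}(\log2H)^d+KH^{d-1}Y^{-\delta}.
\]
Letting first $Y$ and then $H$ tend to infinity proves \eqref{eq:U}.

\subsection{Necessity}

Assume \eqref{eq:U}, and let $B_{M,K}=\{k\in B_M:|x\cdot k|\leq1/(KL)\}$. By \eqref{eq:small0}, \eqref{eq:point} and \eqref{eq:dual} with $H=1$,
\[
N_{M,Y}(B_{M,K})\ll K^{-1}M^d\,(1+I_M(K,Y)).
\]
The case $K=Y=1$ and Theorem \ref{thm:count} show that $\Psi_M(B_M)\ll M^d$. For general $K$, choose $Y$ with $\limsup_MI_M(K,Y)<1$. Applying \eqref{eq:lower} in each coordinate, we get
\begin{equation}\label{eq:K}
\sup_{V\neq0}\Phi_M(V,B_{M,K})\ll M^d/K\qquad(M\geq M_0(K)).
\end{equation}

Put $M'=M/\sqrt H$ and $K=H^{d/2}$, so that $H^{-1}B_M=B_{M',K}$. Let $V\neq0,\R^d$. If $D(V)>M^{3/2}$, then $\Phi_M(V,B_M)\ll M^{d-1/3}$ by Lemma \ref{lem:local}(iii). Otherwise $\fS_M(V)\ll\fS_{M'}(V)$ by Lemma \ref{lem:local}(iv). Rescaling the integral in \eqref{eq:Phi} and using \eqref{eq:K} at $M'$, we obtain
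\[
\Phi_M(V,B_M)\ll H^{\dim V+(d-|J|)/2}\,\Phi_{M'}(V,B_{M',K})\ll H^{\dim V-(d+|J|)/2}M^d.
\]
As $\dim V\leq\min(|J|,d-1)$, this is $O(H^{-1/2}M^d)$. Since $H$ is arbitrary, \eqref{eq:crit} follows. \qed

\section{The counting theorem}\label{sec:count}

In this section we prove Theorem \ref{thm:count}, assuming a divisor estimate (Proposition \ref{prop:one}) whose proof occupies Section \ref{sec:divisor}.

\subsection{The lower bound}

By Lemma \ref{lem:local}(iii) we may assume $D(V)\leq M^{3/2}$; the case $V=0$ is trivial. For $j\notin J$ let $a_j\leq M$ be arbitrary. For $j\in J$ take $a_j\sim2^{-i_j}A_j$ with $1\leq2^{i_j}\leq M^{1/10}$. Every $k\in V_\Z\cap B$ with $a_j\mid k_j$ and $|k_j|\leq2^{-i_j-1}M^2$ for $j\in J$ is then counted. By Lemmas \ref{lem:geom}(ii) and \ref{lem:local}(iv),
\[
N_{M,Y}(B)\gg M^{d-|J|}\fS_M(V)\sum_{(i_j)}\vol_V\{k\in V\cap B:|k_j|\leq2^{-i_j}M^2\text{ for }j\in J\}.
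\]
A given $k_j$ is admitted by $\gg\log\frac{4M^2}{1+|k_j|}$ values of $i_j$. This proves \eqref{eq:lower}.

\subsection{Shortening the divisors}

Put $\eta=1/(8d)$ and $\gamma=\eta/6$. Let $\cZ$ be the set of numbers $2^{-i}M^2\geq1$ with $i\geq0$. For $n\in\Z$ define
\begin{align*}
r_A(n)&=\#\{a\leq A:a\mid n,\ |n|\leq aM^2/A\},\\
r^\flat(n)&=(\log M)^{-1}\#\{(a,Z)\in\N\times\cZ:a\leq M^{1-\eta},\ a\mid n,\ |n|\leq Z\}.
\end{align*}

\begin{prop}\label{prop:one}
For every subgroup $\Lambda\subset\Z^d$, body $B$, index $j$ and $1\leq A\leq M$,
\[
\sum_{k\in\Lambda\cap B}r_A(k_j)\ll\sum_{k\in\Lambda\cap B}\Big(r^\flat(k_j)+M(A/M)^\gamma\,\mathbf 1\{k_j=0\}\Big).
\]
\end{prop}

We have $N_{M,Y}(B)=\sum_{k\in\Z^d\cap B}\prod_jr_{A_j}(k_j)$. Each of the three weights in the proposition is a positive combination of indicator functions of a subgroup of $\Z$ intersected with a symmetric interval. We may therefore apply the proposition to one coordinate after another, absorbing the other weights into $\Lambda$ and $B$. This gives
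\begin{equation}\label{eq:tensor}
N_{M,Y}(B)\ll Y^{-\gamma}M^d+\sum_{J\neq\emptyset}M^{d-|J|}N_J,\qquad N_J=\sum_{k\in\Z^J\cap B}\ \prod_{j\in J}r^\flat(k_j).
\end{equation}

\subsection{Selecting one subspace}

Fix $J\neq\emptyset$ and work in $\R^J$. For $Z\in\cZ^J$ let $B_Z=\{k\in B\cap\R^J:|k_j|\leq Z_j\}$. Let $\mathcal L$ be the set of pairs $z=(a,Z)$ with every $a_j$ dividing $\lfloor M\rfloor!$. It is a finite distributive lattice under the coordinatewise operations $\vee=(\gcd,\max)$ and $\wedge=(\operatorname{lcm},\min)$. The four functions theorem \cite{AD} states that nonnegative functions on such a lattice which satisfy $h_1(z)h_2(z')\leq h_3(z\vee z')h_4(z\wedge z')$ for all $z,z'$ also satisfy $\sum h_1\sum h_2\leq\sum h_3\sum h_4$.

\begin{lem}\label{lem:four}
Let $v\in\Z^J$ have no zero coordinate. For rational subspaces $V\subset\R^J$ containing $v$, put $\phi_z(V)=\pr_V(a)\vol_V(V\cap B_Z)$. Then
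\[
\sum_{z\in\mathcal L}\max_{V\ni v}\phi_z(V)\ll\sup_{V\ni v}\sum_{z\in\mathcal L}\phi_z(V)\ll(\log M)^{|J|}M^{|J|-d}\sup_{V\neq0}\Phi_M(V,B).
\]
\end{lem}

\begin{proof}
The second inequality follows from \eqref{eq:smooth} and Mertens' theorem. For the first, we begin by showing that
\begin{equation}\label{eq:super}
\phi_z(V)\phi_{z'}(V')\leq2^d\,\phi_{z\vee z'}(V+V')\,\phi_{z\wedge z'}(V\cap V').
\end{equation}
Write $a\Z^J=\prod_ja_j\Z$. The left side is the volume of $(V\cap B_Z)\times(V'\cap B_{Z'})$ divided by the covolume of $(V\cap a\Z^J)\times(V'\cap a'\Z^J)$. Consider the map $(k,k')\mapsto k-k'$ onto $V+V'$, whose kernel is a copy of $V\cap V'$. The lattice and the body meet the kernel in those belonging to $z\wedge z'$. Their images lie in the lattice and in twice the body belonging to $z\vee z'$. The central fibre of the body has the largest volume, so \eqref{eq:super} follows from Fubini's theorem.

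Let $f_i(z)$ be the maximum of $\phi_z(V)$ over $V\ni v$ of dimension $i$, attained at $V_i(z)$, with $f_i=0$ if there is no such $V$. Put $S_i=\sum_zf_i(z)$. For a large constant $C=C(d)$, choose $i$ to maximise $C^{i^2}S_i$. The functions $g_\pm=\sum_{j\geq1}C^{\pm2ij}f_{i\pm j}$ then satisfy $\sum_zg_\pm(z)\leq dS_i/C$. By \eqref{eq:super},
\[
f_i(z)f_i(z')\leq2^dg_+(z\vee z')g_-(z\wedge z')\qquad\text{whenever }V_i(z)\neq V_i(z').
\]
Suppose that each fibre of $z\mapsto V_i(z)$ contributes at most $S_i/3$ to $S_i$. Then the fibres can be divided into two groups, each contributing at least $S_i/3$. Take $h_1,h_2$ to be the restrictions of $f_i$ to these groups. The four functions theorem gives $1/9\leq2^dd^2/C^2$, which is false for large $C$. Hence some $V$ has $\sum_z\phi_z(V)\geq S_i/3\gg\sum_jS_j$.
\end{proof}

\subsection{The upper bound}

In view of \eqref{eq:tensor}, the following lemma proves \eqref{eq:upper} with $\delta=\eta/(3d)$.

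\begin{lem}
We have $M^{d-|J|}N_J\ll\sup_{V\neq0}\Phi_M(V,B)+M^{-\eta/(3d)}\Psi_M(B)$.
\end{lem}

\begin{proof}
Put $W=M^{|J|-d}\Psi_M(B)$, $H=M^{\eta/(2d)}$ and $n(a,B')=|a\Z^J\cap B'|$. Then
\[
N_J=(\log M)^{-|J|}\sum_{Z\in\cZ^J}\ \sum_{a_j\leq M^{1-\eta}}n(a,B_Z).
\]
By Lemmas \ref{lem:geom}(ii) and \ref{lem:local}(i), $|\Z^I\cap B|\ll M^{|I|-|J|}W$ for all $I\subset J$. Sort the points $k$ by their support and use the divisor bound. For each body $B'\subset B$ this gives
\begin{equation}\label{eq:div}
\sum_{a_j\leq M^{1-\eta}}n(a,B')\ll M^\eps\big(n(1,B')+M^{-\eta}W\big).
\end{equation}
Call $Z$ \emph{rich} if $n(1,B_Z)\geq W/H$. By \eqref{eq:div}, the other $Z$ contribute $O(M^\eps W/H)$, which is acceptable.

Suppose that rich $Z$ exist. Their coordinatewise minimum $Z_*$ is the minimum of at most $d$ of them. The inequality $|P||P'|\leq|P+P'|\,|(P-P)\cap(P'-P')|$ for finite sets shows that
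\[
n(1,B_Z)\,n(1,B_{Z'})\ll W\,n(1,B_{\min(Z,Z')}).
\]
Hence $n(1,B_{Z_*})\gg H^{-d}W$, and so $n(1,H^{-1}B_{Z_*})\gg M^{-\eta}W$. Only $O(W/M)$ points of $\Z^J\cap B$ have a zero coordinate. So there is $v\in\Z^J$ with no zero coordinate which lies in $H^{-1}B_Z$ for every rich $Z$.

Let $Z$ be rich and suppose $v\notin\langle a\Z^J\cap B_Z\rangle$. For $1/H\leq u\leq1$, the span of $a\Z^J\cap uB_Z$ is then a proper subspace of the span of $\Z^J\cap uB_Z$. Lemma \ref{lem:geom}(i) gives
\[
n(a,B_Z)\ll\frac1H\,\frac{n(1,B_Z)}{n(1,H^{-1}B_Z)}\,n(a,H^{-1}B_Z).
\]
By \eqref{eq:div}, these terms also contribute $O(M^\eps W/H)$. In all remaining terms $n(a,B_Z)\ll\max_{V\ni v}\phi_{(a,Z)}(V)$ by Lemma \ref{lem:geom}(ii), and Lemma \ref{lem:four} completes the proof.
\end{proof}

\section{The divisor estimate}\label{sec:divisor}

We now prove Proposition \ref{prop:one}, say with $j=1$. For $a\in\N$ and $Z\in\cZ$ put
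\[
\Lambda_a=\{k\in\Lambda:a\mid k_1\},\qquad B_Z=\{k\in B:|k_1|\leq Z\},\qquad R_Z(a)=|\Lambda_a\cap B_Z|.
\]
Let $S(A)$, $S^\flat$ and $R_0$ be the sums over $\Lambda\cap B$ of $r_A(k_1)$, $r^\flat(k_1)$ and $\mathbf 1\{k_1=0\}$ respectively. Set $\Omega=S^\flat+MR_0$.

\subsection{Good moduli}

Fix $Z$, let $\cP=\Lambda\cap B_Z$, and define
\[
\widetilde R(a)=\frac{\#\{(k,k')\in\cP^2:a\mid k_1-k_1'\}}{|\cP|},\qquad
\beta(e)=\frac1{|\cP|}\sum_{\substack{u\bmod e\\(u,e)=1}}\Big|\sum_{k\in\cP}\e\Big(\frac{uk_1}e\Big)\Big|^2.
\]
The number $\widetilde R(a)$ lies between $|\Lambda\cap\frac12B_Z|\,|\Lambda_a\cap\frac12B_Z|/|\cP|$ and $|\Lambda_a\cap2B_Z|$. Hence
\begin{equation}\label{eq:beta}
R_Z(a)\asymp\widetilde R(a)=\frac1a\sum_{e\mid a}\beta(e).
\end{equation}
Let $T_Z=\sum_{e\leq M^{1-3\eta/2}}\beta(e)/e$. We have $\beta(1)=|\cP|$, and we may sum \eqref{eq:beta} over $a\leq M^{1-\eta}$. This gives
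\begin{equation}\label{eq:T}
R_Z(1)\leq T_Z,\qquad\sum_{Z\in\cZ}T_Z\ll S^\flat.
\end{equation}

If there is $v\in\Lambda\cap M^{-4\eta}B_Z$ with $v_1>0$, fix one and put $D=v_1\leq M^{2-4\eta}$. Call $a\leq M$ \emph{good} for $Z$ if
\[
v\in\langle\Lambda_a\cap(a/M)^\eta B_Z\rangle,
\]
and \emph{bad} otherwise. If there is no such $v$, we call all $a\leq M$ bad.

\begin{lem}\label{lem:good}
If $a$ is good, then $R_Z(a)\ll a^{-1}\sum_{e\mid(a,D)}\beta(e)$. Moreover $\sum_{e\mid D}\beta(e)/e\ll T_Z$.
\end{lem}

\begin{proof}
Let $c=(a,D)$. The vectors $iv$, $0\leq i<a/c$, lie in distinct cosets of $\Lambda_a$ in $\Lambda_c$. Reduce them modulo a basis of $\langle\Lambda_a\cap B_Z\rangle$ chosen in $\Lambda_a\cap B_Z$. This shows that each of these cosets meets $dB_Z$. Hence $(a/c)R_Z(a)\leq|\Lambda_c\cap(d+1)B_Z|\ll R_Z(c)$, and the first claim follows from \eqref{eq:beta}.

Averaging $\sum_{e\mid(a,D)}\beta(e)$ over $a$ modulo $D$ gives
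\begin{equation}\label{eq:avg}
\sum_{e\mid D}\frac{\beta(e)}e=\sum_{c\mid D}w(c)\widetilde R(c),\qquad w(c)=\frac{\varphi(D/c)}{D/c}.
\end{equation}
The terms with $c\leq M^{1-3\eta/2}$ involve only $e\leq M^{1-3\eta/2}$, so they sum to at most $T_Z$. It remains to show that they make up a positive proportion of \eqref{eq:avg}.

On the divisors of $D$, the function $\widetilde R$ is a positive combination of the functions $\mathbf 1\{c\mid g\}$ with $g\mid D$. Fix $g$ and choose $c\mid g$ at random, with probability proportional to $w(c)$. If $p^u\|g$, then $v_p(c)$ is uniform on $\{0,\dots,u\}$, except that the value $u$ may have its weight multiplied by $p/(p-1)$. Its mean is therefore at most $u/2+1/p$. So the mean of $\log c$ is at most
\[
\tfrac12\log D+\sum_{p\mid D}\frac{\log p}p\leq(1-2\eta+o(1))\log M.
\]
By Markov's inequality, $c\leq M^{1-3\eta/2}$ with probability $\gg1$.
\end{proof}

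Define the finite quantity
\[
\Delta=\Omega^{-1}\max_{Z\in\cZ}\ \sum_{a\text{ bad for }Z}(M/a)^\gamma R_Z(a).
\]
We have $S(A)\leq\sum_{i\geq0}\sum_{a\sim2^{-i}A}R_{2^{-i}M^2}(a)$. By Lemma \ref{lem:good}, the good $a$ in one dyadic range contribute $O(T_Z)$. Therefore, by \eqref{eq:T},
\begin{equation}\label{eq:SA}
S(A)\ll S^\flat+\Delta\,(A/M)^\gamma\,\Omega\qquad(1\leq A\leq M).
\end{equation}
So Proposition \ref{prop:one} will follow once we show that $\Delta\ll1$.

\subsection{Bad moduli}

The next lemma bounds $\Delta$ by a constant plus a small multiple of itself.

\begin{lem}\label{lem:bad}
Fix $Z$ for which $v$ exists, and let $U\geq U_0(d)$ be a power of two. Let $\cA$ be the set of bad $a\in[M/U^2,M]$ with $U\Omega/M<R_Z(a)\leq2U\Omega/M$. Then
\[
\sum_{a\in\cA}R_Z(a)\ll U^{-\eta/2}(1+\Delta)\Omega.
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:one}]
If $v$ does not exist, then $R_Z(1)\ll M^{4\eta d}R_0=M^{1/2}R_0$ by Lemma \ref{lem:geom}(i). The divisor bound then gives
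\[
\sum_{a\leq M}(M/a)^\gamma R_Z(a)\ll MR_0+M^{\gamma+\eps}R_Z(1)\ll\Omega.
\]
Suppose that $v$ exists, and let $C$ be large. The $a$ with $R_Z(a)\leq2C(M/a)^{1/2}\Omega/M$ contribute $O(C\Omega)$ to the same weighted sum. Every other bad $a$ lies in the set $\cA$ for some $U\geq C$, and has weight $(M/a)^\gamma\leq U^{\eta/3}$. By Lemma \ref{lem:bad},
\[
\Delta\ll C+C^{-\eta/6}(1+\Delta),
\]
with an implied constant independent of $C$. Taking $C=C(d)$ large enough gives $\Delta\ll1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bad}]
By \eqref{eq:T} we may assume $U\ll M$. Put
\[
t=U^{-3\eta},\qquad\omega(a)=\frac{R_Z(a)}{|\Lambda_a\cap tB_Z|},\qquad\cP_a=\{k\in\Lambda_a\cap tB_Z:k_1\neq0\}.
\]
Then $\omega(a)\ll t^{-d}=U^{3/8}$. For $a\in\cA$ we have $R_Z(a)\geq UR_0$, so $|\Lambda_a\cap tB_Z|\geq2R_0$. It follows that
\begin{equation}\label{eq:pairs}
\sum_{a\in\cA}R_Z(a)\leq2\sum_{a\in\cA}\ \sum_{k\in\cP_a}\omega(a),
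\end{equation}
and the same holds for any subset of $\cA$. Let $a\in\cA$ and $a'\mid a$. Since $a$ is bad, $v\notin\langle\Lambda_a\cap U^{-2\eta}B_Z\rangle$. Comparing the integrands in Lemma \ref{lem:geom}(i), we find
\begin{equation}\label{eq:gain}
\omega(a)\ll\omega(a')\ \text{ always},\qquad\omega(a)\ll U^{-\eta}\omega(a')\ \text{ if }v\in\langle\Lambda_{a'}\cap tB_Z\rangle.
\end{equation}

\emph{Step 1: large $U$.} Suppose $U\geq(\log M)^{4/\eta}$. Let $I=\lceil M^{\eta/2}\rceil$, so that $Iv\in tB_Z$. Fix $c\mid D$ and note that $v\in\Lambda_c$. If $(a,D)=c$ and $a\mid k_1$, then $a/c$ is coprime to $D/c$ and hence divides $k_1/(k_1,D)$. Thus
\[
\sum_{a:\,(a,D)=c}|\cP_a|\leq\sum_{k\in\cP_c}\tau\Big(\frac{|k_1|}{(k_1,D)}\Big)
\leq\sum_{k\in\Lambda_c\cap2tB_Z}\frac1I\sum_{i=1}^I\tau\Big(\frac{|k_1+iD|}{(k_1,D)}\Big),
\]
with vanishing arguments omitted. By (S3) this is $\ll|\Lambda_c\cap tB_Z|\log M$. Now use \eqref{eq:gain} with $a'=c$, then \eqref{eq:beta} and Lemma \ref{lem:good}. We find that \eqref{eq:pairs} is
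\[
\ll U^{-\eta}\log M\sum_{c\mid D}R_Z(c)\ll U^{-\eta}(\log M)^2T_Z\ll U^{-\eta/2}\Omega.
\]
From now on we assume $U<(\log M)^{4/\eta}$.

\emph{Step 2: locating a prime.} Put $P_0=U^{2/\gamma}$, and let $P$ run over the numbers $2^iP_0$ with $0\leq i<U^4$. There are $O(M/U^3)$ integers $a\leq M$ with no prime factor in any of the intervals $(P,2P]$. This follows from (S1) if $2^{U^4}P_0\leq M$, and from (S2) otherwise. Such $a\in\cA$ contribute $O(U^{-2}\Omega)$ to $\sum R_Z(a)$.

To every other $a\in\cA$ attach the least $P$ for which $(P,2P]$ contains a prime factor of $a$. Write $\nu_P(n)$ for the number of distinct primes in $(P,2P]$ which divide $n$, and put $E=U^{\eta/4}$. We split the pairs $(a,k)$ in \eqref{eq:pairs} into two classes.

\emph{Step 3: pairs with $\nu_P(k_1)\leq E\nu_P(a)$.} Distribute such a pair equally among the $\nu_P(a)$ primes $p\in(P,2P]$ dividing $a$, and set $a'=a/p$. Each share is at most $E/\nu_P(k_1)$. A given triple $(P,a',k)$ receives at most $\nu_P(k_1)$ shares, hence total weight at most $E$. The integer $a'$ lies in $[M/(2PU^2),M/P]$ and has no prime factor in $(P_0,P]$. If $a'$ is good, then $v\in\langle\Lambda_{a'}\cap tB_Z\rangle$, because $P_0^{-\eta}\leq t$. Summing over $k$ and using \eqref{eq:gain}, we see that these pairs contribute
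\[
\ll E\sum_P\Big(U^{-\eta}\sum_{a'\text{ good}}R_Z(a')+\sum_{a'\text{ bad}}R_Z(a')\Big).
\]
Since $a'\leq M/P$, the bad $a'$ give at most $E\sum_PP^{-\gamma}\Delta\Omega\ll U^{-1}\Delta\Omega$.

For the good $a'$, apply Lemma \ref{lem:good} and write $a'=en$ with $e\mid D$. Split $n$ into $O(\log U)$ ranges $n\sim T=2^{-i}M/(Pe)$, where $T\geq1$. By (S1), the sum of $1/n$ over one range is
\[
\ll\log U\Big(\frac1{\log P}+\frac1{\log2T}\Big).
\]
For fixed $e$ and $i$, both $P$ and $T$ run through at most $U^4$ terms of a geometric progression of ratio $2^{\pm1}$. The sum over $P$ is therefore $O((\log U)^2)$. In total the good $a'$ give
\[
\ll EU^{-\eta}(\log U)^3\sum_{e\mid D}\beta(e)/e\ll U^{-\eta/2}\Omega.
\]

\emph{Step 4: pairs with $\nu:=\nu_P(k_1)>E\nu_P(a)$.} Fix $P$ and put $m=28/\eta$, so that $E^m=U^7$. Here $\nu_P(k_1/a)\geq\nu/2\geq2m$. So there are $\gg\nu^m$ products $q$ of $m$ distinct primes from $(P,2P]$ which divide $k_1/a$. For each of them, $b=aq$ divides $k_1$ and satisfies $\nu_P(b)\leq(m+1)\nu/E$. A given $(b,k)$ therefore arises in $O((\nu/E)^m)$ ways. Hence the number of pairs $(a,k)$ is $O(U^{-7})$ times the number of pairs $(b,k)$.

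We have $M\leq MP^m/U^2\leq b\leq M(2P)^m$, so $b$ lies in one of $O(\log U)$ ranges $b\sim A'$ with $A'\geq M$. The complementary divisor satisfies $|k_1|/b\leq2tM^2/A'\leq M^2/A'$. It is therefore counted by $r_{M^2/A'}(k_1)$. By \eqref{eq:SA}, each range contains $O((1+\Delta)\Omega)$ pairs $(b,k)$. There are $U^4$ values of $P$, and $\omega(a)\ll U$. So these pairs contribute $O(U^{-1}(1+\Delta)\Omega)$ to \eqref{eq:pairs}.
\end{proof}

This completes the proofs of Theorems \ref{thm:count} and \ref{thm:main}.

\section{Diophantine conditions}\label{sec:dioph}

Write $\cE_M(V)=M^{-d}\Phi_M(V,B_M)$. Both $\cE_M(0)$ and $\cE_M(\R^d)$ are bounded. By Lemma \ref{lem:local}(iii), it therefore suffices to check \eqref{eq:crit} for subspaces with $D(V)\leq M^{3/2}$. For these,
\begin{equation}\label{eq:crude}
\cE_M(V)\ll M^{\eps-|J(V)|}\vol_V(V\cap B_M).
\end{equation}

\subsection{Proof of Theorem \ref{thm:three}}

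Let $d=3$. By \eqref{eq:crude}, only subspaces with $\vol_V(V\cap B_M)\geq M^{|J|-1/2}$ matter. This excludes the coordinate axes, the coordinate planes and the lines with $|J|=3$. Two families remain.

\emph{Lines $(k_i,k_j)\in\R(q,-r)$ in a coordinate plane}, with $(r,q)=1$ and $q\geq1$. Put $\theta=|x_i/x_j-r/q|$. The volume condition forces $\theta\ll M^{-5/2}$ and $r\asymp q\ll M^{1/2}$, so $r/q$ is a convergent of $x_i/x_j$. The volume is then $\asymp M^2q^{-1}(1+M^3\theta)^{-1}$. If $p^e\|rq$, a direct computation gives $\sigma_p(V)=1+1/p+e(1-1/p)$. Hence $\fS_M(V)\asymp\tau^*(rq)\log M$ for $r,q\leq M$.

\emph{Planes $w^\perp$}, with $w$ primitive. Put $\theta=|w\times x|/|w|$. The volume is $\asymp M^4|w|^{-1}(1+M^3\theta)^{-1}$. The volume condition forces $\theta\ll M^{-3/2}$, so we may take $w\in\N^3$ with all $w_j\asymp|w|$. In terms of Ramanujan sums, $(1-1/p)(1+v_p(k))=\sum_{n\geq0}p^{-n}c_{p^n}(k)$. Inserting this in the definition shows that $\sigma_p(V)$ is the Euler factor of $\fS(w)$ at $p$. Thus $\fS_M(V)\leq\fS(w)$, and the two are comparable when $|w|\leq M^2$.

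In both cases $X_j\gg M^2/(1+M^3\theta)$ for $j\in J$. Lemma \ref{lem:local}(ii) now gives, respectively,
\begin{equation}\label{eq:two}
\cE_M(V)\ll\frac{\tau^*(rq)\log M}{q\,(1+M^3\theta)^{1/2}},\qquad
\cE_M(V)\ll\frac{M\,\fS(w)}{|w|\,(1+M^3\theta)^{1/2}}.
\end{equation}
The reverse inequalities hold when $M^3\theta\leq1$, provided that $r,q\leq M$ or $|w|\leq M^2$ respectively.

If some ratio is rational, the line with $\theta=0$ violates \eqref{eq:crit}. Otherwise always $\theta>0$, and for each fixed $V$ the bounds \eqref{eq:two} tend to zero. Uniformly in $M$ they are
\[
\ll\frac{\tau^*(rq)\log(1/\theta)}q\qquad\text{and}\qquad\ll\frac{\fS(w)}{(|w|^2|w\times x|)^{1/3}}.
\]
For the $n$th convergent, $\log(1/\theta)\asymp\log q_{n+1}$. So (i) and (ii) say that these quantities tend to zero as $q\to\infty$ and $|w|\to\infty$, and they imply \eqref{eq:crit}.

Conversely, suppose that one of the two quantities stays away from zero along an infinite sequence, and take $M=\theta^{-1/3}$. Then $\log M\gg q^{1-\eps}$ in the first case, and $M\gg|w|^{1-\eps}$ in the second. The reverse inequalities in \eqref{eq:two} therefore apply and give $\cE_M(V)\gg1$. So \eqref{eq:crit} fails. \qed

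\subsection{Proof of Corollary \ref{cor:alg}}

For $J\neq\emptyset$ put $n=|J|$ and $r=\dim_\Q\sum_{j\in J}\Q x_j$. The integer relations among the $x_j$, $j\in J$, span a subspace $V\subset\R^J$ of dimension $n-r$. For it $\cE_M(V)\gg M^{2(n-r)-n}$. So \eqref{eq:crit} fails if $r\leq n/2$.

Now suppose that $r>n/2$ for all $J$, and let $V\neq\R^d$ have $J(V)=J$. Schmidt's theorem on linear forms with algebraic coefficients \cite[Chapter VI]{Sc} gives $|x\cdot k|\gg|k|^{1-r-\eps}$ for all $k\in\Z^J$ with $x\cdot k\neq0$. Let $s_1\leq\dots\leq s_n$ be the successive minima of $B_M\cap\R^J$. All are at least $M^{-2}$, and Schmidt's bound shows that $s_i\gg M^{d/r-2-\eps}$ for $i>n-r$. By Minkowski's second theorem,
\[
\vol_V(V\cap B_M)\ll(s_1\cdots s_{\dim V})^{-1}\ll M^{2(n-r)+\max(0,\,2r-d)+\eps}.
\]
If $n<d$, the exponent is at most $n-1+\eps$. If $n=d$, it equals $d+\eps$, but since $\dim V<d$ we save a further factor $M^{2-d/r}\geq M^{1/d}$. In both cases \eqref{eq:crude} gives $\cE_M(V)\ll M^{-1/d+\eps}$, and \eqref{eq:crit} holds. \qed

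\begin{thebibliography}{EMM05}

\bibitem[AD78]{AD} R.~Ahlswede and D.~E. Daykin, \emph{An inequality for the weights of two families of sets, their unions and intersections}, Z. Wahrsch. Verw. Gebiete \textbf{43} (1978), 183--185.

\bibitem[BT77]{BT} M.~V. Berry and M.~Tabor, \emph{Level clustering in the regular spectrum}, Proc. Roy. Soc. London A \textbf{356} (1977), 375--394.

\bibitem[BL22]{BL} V.~Blomer and J.~Li, \emph{Correlations of values of random diagonal forms}, arXiv:2211.02469.

\bibitem[Cas59]{Ca} J.~W.~S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem[EMM98]{EMM98} A.~Eskin, G.~Margulis and S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998), 93--141.

\bibitem[EMM05]{EMM05} A.~Eskin, G.~Margulis and S.~Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of Math. \textbf{161} (2005), 679--725.

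\bibitem[HB10]{HB} D.~R. Heath-Brown, \emph{Pair correlation for fractional parts of $\alpha n^2$}, Math. Proc. Cambridge Philos. Soc. \textbf{148} (2010), 385--407.

\bibitem[KMW26]{KMW} W.~Kim, J.~Marklof and M.~Welsh, \emph{Values of ternary quadratic forms at integers and the Berry-Tabor conjecture for $3$-tori}, arXiv:2601.03209.

\bibitem[LMW23]{LMW} E.~Lindenstrauss, A.~Mohammadi and Z.~Wang, \emph{Quantitative equidistribution and the local statistics of the spectrum of a flat torus}, arXiv:2305.18261.

\bibitem[Mar02]{Ma02} J.~Marklof, \emph{Pair correlation densities of inhomogeneous quadratic forms II}, Duke Math. J. \textbf{115} (2002), 409--434.

\bibitem[Mar03]{Ma03} J.~Marklof, \emph{Pair correlation densities of inhomogeneous quadratic forms}, Ann. of Math. \textbf{158} (2003), 419--471.

\bibitem[Rat91]{Ra} M.~Ratner, \emph{On Raghunathan's measure conjecture}, Ann. of Math. \textbf{134} (1991), 545--607.

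\bibitem[Sar81]{Sa81} P.~Sarnak, \emph{Asymptotic behavior of periodic orbits of the horocycle flow and Eisenstein series}, Comm. Pure Appl. Math. \textbf{34} (1981), 719--739.

\bibitem[Sar97]{Sa97} P.~Sarnak, \emph{Values at integers of binary quadratic forms}, Harmonic analysis and number theory, CMS Conf. Proc. \textbf{21} (1997), 181--203.

\bibitem[Sch80]{Sc} W.~M. Schmidt, \emph{Diophantine approximation}, Lecture Notes in Math. 785, Springer, 1980.

\bibitem[Shi80]{Sh} P.~Shiu, \emph{A Brun-Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. \textbf{313} (1980), 161--170.

\bibitem[TV06]{TV} T.~Tao and V.~Vu, \emph{Additive combinatorics}, Cambridge Univ. Press, 2006.

\bibitem[Ten15]{Te} G.~Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, third ed., Amer. Math. Soc., 2015.

\bibitem[Van00]{VK} J.~M. VanderKam, \emph{Correlations of eigenvalues on multi-dimensional flat tori}, Comm. Math. Phys. \textbf{210} (2000), 203--223.

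\end{thebibliography}

\end{document}
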